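# The Erdős–Simonovits problem at and below the chromatic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Simonovits asked for the largest minimum degree $\psi(n,K_r,t)$ of an $n$-vertex $K_r$-free graph with chromatic number at least $t$. We prove that for all fixed $r\ge3$ and $t\ge r+2$,
$$\psi(n,K_r,t)=\frac{2r-5}{2r-3}\,n-\Theta\big(n^{1-1/(t-r+1)}\big).$$
Moreover, every triangle-free graph with minimum degree at least $n/3$ is 4-colourable. This remains true down to minimum degree $n/3-cn^{2/3}$, and the exponent $2/3$ is best possible.

## 1. Introduction

Put $\theta_r=(2r-5)/(2r-3)$. The study of $\psi$ goes back to Erdős and Simonovits [6].

### Previous results

We have $\psi(n,K_3,3)\sim 2n/5$ by Andrásfai, Erdős and Sós [2], and $\psi(n,K_3,4)\sim10n/29$ by Häggkvist [9] and Jin [10]. Hajnal's construction [6] gives $\psi(n,K_3,t)\ge n/3-o(n)$ for every $t$. Thomassen [17] proved that minimum degree $(1/3+\varepsilon)n$ forces bounded chromatic number. Brandt and Thomassé [5] proved that minimum degree *strictly greater* than $n/3$ forces 4-colourability. Goddard and Lyle [8] and Nikiforov [16] deduced that $K_r$-free graphs with $\delta>\theta_rn$ are $(r+1)$-colourable. Allen, Böttcher, Griffiths, Kohayakawa and Morris [1] determined the chromatic threshold of every graph.

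At and below the threshold, the best results we know of are the following.

* Łuczak and Thomassé [15] proved that triangle-free graphs with $\delta\ge n/3$ have $\chi\le1665$. They also bounded $\chi$ when $\delta\ge n/3-O(1)$.
* Bourneuf, Charbit and Thomassé [4] proved that $\chi$ is bounded in terms of $\eta>0$ when $\delta\ge n/3-n^{1-\eta}$.
* Kim, Liu, Shangguan, Wang, Wu and Xue [12] proved that $K_r$-free graphs with $\delta\ge(\theta_r-o(1))n$ and $\chi\to\infty$ resemble Hajnal's construction.

### New results

We determine the order of the second term of $\psi$ for every clique and every $t\ge r+2$.

**Theorem 1.** *Let $r\ge3$ and $t\ge r+2$. There are $c,C>0$ such that, for all large $n$,*
$$\theta_rn-Cn^{1-1/(t-r+1)}\le\psi(n,K_r,t)\le\theta_rn-cn^{1-1/(t-r+1)}.$$
*The upper bound holds for every $n$ for which $\psi$ is defined.*

**Corollary 2.** *For each $r\ge3$ there is $c>0$ such that every $n$-vertex $K_r$-free graph with $\delta\ge\theta_rn-cn^{2/3}$ is $(r+1)$-colourable. In particular, every triangle-free graph with $\delta\ge n/3$ is 4-colourable.*

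Theorem 1 also gives the optimal bound in the theorem of Bourneuf, Charbit and Thomassé. If $0<\eta<1$, $1/\eta\notin\mathbb Z$ and $n$ is large, then the maximum chromatic number of a triangle-free graph with $\delta\ge n/3-n^{1-\eta}$ is exactly $\max\{4,\,2+\lfloor1/\eta\rfloor\}$.

The upper bound follows from a structure theorem that holds a linear distance below the threshold. It says that a structure of Hajnal's type is the only way to force even one extra colour.

**Theorem 3.** *For every $r\ge3$ there is $\varepsilon>0$ with the following property. Let $G$ be an $n$-vertex $K_r$-free graph with $\chi(G)\ge r+2$ and $\delta(G)\ge\theta_rn-b$, where $0\le b\le\varepsilon n$. Then $b>0$, and one can delete $r-2$ independent sets so that every non-bipartite component of the remaining graph has at most $10rb$ vertices and odd girth at least $n/(2r^2b)$.*

### Tools and outline

Besides standard facts on ultraproducts, the weak regularity lemma and the Borsuk–Ulam theorem, we use two results.

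**Theorem A** (Łuczak, Polcyn and Reiher [14]). *Let $G$ be a finite maximal triangle-free graph. Suppose that for each $m\in\{2,3,4\}$, every sequence of $3m$ vertices (repetitions allowed) has $m+1$ terms with a common neighbour. Then $G$ is a blow-up of an Andrásfai graph or a Vega graph.*

These graphs are described in Lemma 7.

**Theorem B** (Kierstead, Szemerédi and Trotter [11]). *For each $d\ge2$ there is $c_d$ such that every $N$-vertex graph with no odd cycle shorter than $c_dN^{1/d}$ is $(d+1)$-colourable.*

The main difficulty is that the chromatic number may be carried by $o(n)$ vertices. We therefore pass to a limit that retains these vertices (Section 2). Section 3 treats limits that split into three equal independent sets. Every other limit reduces to a finite graph in which vertices may have weight zero, and Section 4 treats these. Section 5 combines the two cases and passes to $K_r$. Section 6 proves Theorems 3 and 1.

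Whenever indices $i,j,k$ occur together, $\{i,j,k\}=\{1,2,3\}$.

## 2. Limit graphs

Let $(G_s)$ be finite graphs with non-negative vertex weights of a fixed total. Their *limit graph* $G$ is their ultraproduct along a non-principal ultrafilter; "most $s$" refers to this ultrafilter. An *internal* set is an ultraproduct of vertex sets, and its measure $\mu$ is the limit of their weights. Neighbourhoods are internal, and we put $d(v)=\mu(N(v))$. A finite weighted graph is the limit of a constant sequence.

The measure $\mu$ extends to the Loeb measure, for which Fubini's theorem holds. We use the following terms for internal sets.

* $X\preceq Y$ means $\mu(X\setminus Y)=0$, and $X\approx Y$ means $X\preceq Y\preceq X$.
* $X$ *touches* $Y$ if $\mu(X\cap Y)>0$.
* $X$ is *complete* to $Y$ if $Y\preceq N(x)$ for almost every $x\in X$.
* $X$ is *anticomplete* to $Y$ if $\mu(N(x)\cap Y)=0$ for almost every $x\in X$.

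The last two relations are symmetric by Fubini's theorem. If $G$ is triangle-free and $X$ is complete to $Y$, then no neighbourhood touches both $X$ and $Y$. The word *independent* always means that there are no edges at all.

A set is *closed* if it is a countable intersection of internal sets. Finite unions of closed sets are closed. If $X_1,\dots,X_q$ are internal and $F\subseteq\mathbb R^q$ is closed, then $\{v:(\mu(N(v)\cap X_a))_{a\le q}\in F\}$ is closed. Countable saturation gives:

**(S)** If the intersection of a decreasing sequence of closed sets is independent, then one of its terms is independent.

In particular, every closed independent set lies in an internal independent set. Call $G$ *4-coverable* if it is covered by four closed independent sets. In that case most $G_s$ are 4-colourable.

## 3. Limit graphs with a tripartition

In this section $G$ is a triangle-free limit graph with vertex set $V$, with $\mu(V)=3$, and with $d(v)\ge1$ for **every** vertex $v$. Partitions are into internal sets and are taken up to null sets. For an internal set $X$, put
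$$D(X)=\{v:N(v)\preceq X\}.$$
This set is closed. Adjacent vertices have disjoint neighbourhoods, so
$$\mu(X\cup Y)<2\quad\Longrightarrow\quad\text{no edge joins }D(X)\text{ to }D(Y).\tag{1}$$

A *tripartition* consists of three disjoint independent internal sets of measure 1. Call $G$ *degenerate* if some internal set of measure 2 is anticomplete to itself. Such a set is complete to its complement, so a degenerate graph has a vertex of degree at least 2.

Let $\Lambda$ be the graph on nine vertices $a_i,b_i,c_i$ ($i=1,2,3$) with edges
$$a_ib_j\ \ (\text{all }i,j),\qquad a_ic_i,\qquad b_ic_i,\qquad c_ic_j\ \ (i\ne j).$$
It has a 4-colouring with classes $\{a_1,a_2,a_3\}$ and $\{b_{i+1},c_i\}$, with indices modulo 3.

Call $G$ *good* if it is 4-coverable and, in the case that all its degrees equal 1, it also has a homomorphism to $\Lambda$. Since $\Lambda$ contains a triangle, a 3-colourable and 4-coverable graph is good.

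**Proposition 4.** *If $G$ has a tripartition, then $G$ is good or degenerate.*

We first treat two special configurations.

**Lemma 5.** *Suppose that $V$ is partitioned into sets $A_i,B_i,C_i$ $(i=1,2,3)$, where $A_i$ is complete to $B_j$ for $i\ne j$, and $C_i$ is complete to $A_i\cup B_i$. Suppose also that*
$$\mu(A_i)=\mu(B_i)=\alpha_i\in(0,\tfrac12],\qquad \mu(C_i)=\alpha_i-\kappa,\qquad \kappa=\alpha_1+\alpha_2+\alpha_3-1\ge0.$$
*Then $G$ is good.*

*Proof.* Let $A,B,C$ be the respective unions, and put
$$P_i=A_j\cup A_k\cup C_i,\qquad Q_i=B_j\cup B_k\cup C_i,\qquad T_i=A_i\cup B_i\cup C_j\cup C_k.$$
No neighbourhood touches two sets that are complete to each other. Hence every vertex lies in one of $D(A)$, $D(B)$, $D(C)$, $D(P_i)$, $D(Q_i)$, $D(T_i)$.

Suppose for the moment that $\kappa=0$. Call $i$ *exceptional* if $C_j\cup C_k$ is anticomplete to itself. At most one index is exceptional. Indeed, if 2 and 3 both were, the degrees of typical vertices of $C_1$ and $C_2$ would give $2\alpha_1\ge1$ and $2\alpha_2+\alpha_3\ge1$. Since $\sum\alpha_i=1$, this forces $\alpha_2\ge\alpha_1\ge1/2$, contradicting $\alpha_3>0$.

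As $\mu(C)=1-2\kappa$, it follows that $D(C)=\varnothing$, whether or not $\kappa=0$.

We have $\mu(A\cup T_i)=2$. So if $v\in D(A)$ is adjacent to $w\in D(T_i)$, their neighbourhoods have measure 1 and partition $A\cup T_i$. Hence
$$C_j\cup C_k\preceq N(w),\qquad A_j\cup A_k\preceq N(v),\qquad \mu(A_i\setminus N(v))=\kappa.\tag{2}$$

Cover $D(A)$ by three closed sets $D_i(A)$ as follows. If $\kappa>0$, put $v$ in $D_i(A)$ whenever $i$ maximises $\mu(A_i\setminus N(v))$. If $\kappa=0$, put all of $D(A)$ in a single $D_i(A)$, using the exceptional index if there is one. By (2), no edge joins $D_i(A)$ to $D(T_j)$ for $j\ne i$. Define $D_i(B)$ in the same way.

For $i\ne j$ we have
$$\mu(A\cup P_i)=1+\alpha_i,\quad \mu(P_i\cup P_j)=2-\alpha_k,\quad \mu(P_i\cup T_j)=2-\alpha_i.$$
All these numbers are less than 2, and the same holds with $B,Q$ in place of $A,P$. Assign the closed sets
$$D(Q_i)\cup D_i(B),\qquad D(P_i)\cup D_i(A),\qquad D(T_i)$$
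to $a_i,b_i,c_i$ respectively. They cover $V$, and by (1) edges run only between sets assigned to adjacent vertices of $\Lambda$. This gives both a homomorphism to $\Lambda$ and a cover by four closed independent sets. ∎

**Lemma 6.** *Let $(J,X,X')$ and $(J,Y,Y')$ be partitions of $V$ into independent sets of measure 1. Put*
$$P=X\cap Y,\quad P'=X'\cap Y',\quad Q=X\cap Y',\quad Q'=X'\cap Y.$$
*Suppose that $\mu(P)=1/2$, or that there are both a $P$–$P'$ edge and a $Q$–$Q'$ edge. Then $G$ is good or degenerate.*

*Proof.* We have $\mu(P)=\mu(P')=1-\mu(Q)=1-\mu(Q')$. Every $x\in P$ satisfies $N(x)\preceq J\cup P'$, and similarly for the other three sets. So a $P$–$P'$ edge forces $2\le1+2\mu(P)$, and likewise for $Q$. Under either hypothesis, all four sets therefore have measure $1/2$.

If $xx'$ is a $P$–$P'$ edge, then $N(x)\approx P'\cup E$ and $N(x')\approx P\cup E'$, where $E,E'$ partition $J$ into halves. Apply the same observation to the other $P$–$P'$ edges at $x$ and at $x'$. It shows that $P$ is complete to $P'\cup E$ and that $P'$ is complete to $E'$. A $Q$–$Q'$ edge similarly gives halves $F,F'$ of $J$.

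Suppose both kinds of edge exist. Exchanging $(Q,F)$ with $(Q',F')$ if necessary, assume $\mu(E\cap F)>0$. Then Lemma 5 applies with $\kappa=\mu(E\cap F)$ and
$$(A_i)=(P,\,Q,\,E'\cap F'),\quad (B_i)=(Q',\,P',\,E\cap F),\quad (C_i)=(E\cap F',\,E'\cap F,\,\varnothing).$$

Suppose only one kind exists, say $P$–$P'$. Then $R=Q\cup Q'$ is complete to $J$, so cyclically consecutive sets among $P,P',E',R,E$ are complete to each other. Thus $D(P\cup R)$, $D(P'\cup R)$, $D(P'\cup E)$ and $D(P\cup J)$ cover $V$. They are independent by (1). A typical vertex of $E$ has degree at least $3/2$, so $G$ is good.

If neither kind exists, then $V\setminus J$ shows that $G$ is degenerate. ∎

### Proof of Proposition 4

Let $I_1,I_2,I_3$ be a tripartition, with indices modulo 3. The following monotonicity is a form of Graver's argument for tripartite graphs (see [3]). For $x\in I_i$ put
$$f(x)=\mu(I_{i+1}\setminus N(x)),\qquad g(x)=\mu(I_{i-1}\cap N(x)).$$
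Then $d(x)=1-f(x)+g(x)$, so $f(x)\le g(x)$. Write $x\to y$ for an edge with $x\in I_i$ and $y\in I_{i+1}$. Disjointness of neighbourhoods gives
$$x\to y\quad\Longrightarrow\quad g(x)\le f(y),\tag{3}$$
with equality only if $N(x)$ and $N(y)$ induce a partition of $I_{i+2}$.

Call $z$ *rainbow* if $J=N(z)$ touches all three $I_i$. For such $z$, write $J_i=J\cap I_i$ and $p_i=\mu(J_i)>0$. Call a pair $(x,y)\in J_i\times J_{i+1}$ *split* if $\mu(N(x)\cap N(y))=0$.

**Case 1: there is no rainbow vertex.**

The closed sets $V_i=\{v:\mu(N(v)\cap I_i)=0\}$ cover $V$. For $v\in V_i$ put $\tau_i(v)=\mu(N(v)\cap I_{i-1})/d(v)$. Then $N(v)$ has measure at least $\tau_i(v)$ in $I_{i-1}$ and at least $1-\tau_i(v)$ in $I_{i+1}$. Hence, for an edge $vw$:

* if $v\in V_i$ and $w\in V_{i+1}$, then $\tau_i(v)\le\tau_{i+1}(w)$;
* if $v,w\in V_i$, then $\tau_i(v)+\tau_i(w)=1$.

For an interval $L$, let $V_iL=\{v\in V_i:\tau_i(v)\in L\}$. If some $V_i[\frac12,\frac12]$ contains an edge $vw$, apply Lemma 6 to $(I_i,I_{i+1},I_{i-1})$ and $(I_i,N(v),N(w))$.

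Otherwise, by (S), there is a small $\eta>0$ such that each $V_i[\frac12-2\eta,\frac12+2\eta]$ is independent. The following four closed sets are then independent and cover $V$:
$$V_1[\tfrac12-2\eta,\tfrac12+\eta],\qquad V_1[\tfrac12+\eta,1]\cup V_2[0,\tfrac12],$$
$$V_2[\tfrac12,1]\cup V_3[0,\tfrac12-\eta],\qquad V_3[\tfrac12-\eta,1]\cup V_1[0,\tfrac12-2\eta].$$
The three sets $V_i(\frac12,1]\cup V_{i+1}[0,\frac12]$, which need not be closed, show that $G$ is 3-colourable. So $G$ is good.

**Case 2: for some rainbow vertex, some triple $(x_1,x_2,x_3)\in J_1\times J_2\times J_3$ contains no split pair.**

Choose a common neighbour $y_i\in I_i$ of $x_j$ and $x_k$. Then
$$x_1\to y_2\to x_3\to y_1\to x_2\to y_3\to x_1.$$
All values of $f$ and $g$ on this hexagon are equal, say to $\tau$, and equality holds in (3) on each edge. So almost every vertex of $I_i$ is adjacent to exactly one end of each of the edges $x_jy_k$ and $y_jx_k$. Thus $V$ is partitioned by the sets
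$$A_i=I_i\cap N(y_j)\cap N(y_k),\quad B_i=I_i\cap N(x_j)\cap N(x_k),\quad C_i=N(x_i)\cap N(y_i).$$

Any $x\in A_i$ can replace $x_i$ in the hexagon. Equality in (3) then gives $N(x)\approx N(x_i)\approx B_j\cup B_k\cup C_i$. The analogous statement holds for $B_i$. This proves the completeness conditions of Lemma 5.

Inside $I_i$, the sets $N(x_{i+1})$ and $N(x_{i+2})$ have measures $\tau$ and $1-\tau$. Their intersection there is $B_i$, and the complement of their union is $A_i$ up to a null set. Hence $\mu(A_i)=\mu(B_i)=:\alpha_i\le1/2$. Also $J_i\preceq A_i$, so $\alpha_i>0$ and $\sum\alpha_i\ge1$. Finally, $d(x_i)=1$ gives $\mu(C_i)=1-\alpha_j-\alpha_k$. So Lemma 5 applies.

**Case 3: rainbow vertices exist, and for each of them every such triple contains a split pair.**

Fix a rainbow vertex $z$. If $(x,y)\in J_i\times J_{i+1}$ is split, then $J,N(x),N(y)$ have measure 1 and partition $V$. Therefore
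$$p_1+p_2+p_3=1,\qquad g(x)=f(x)=p_{i+1},\qquad g(y)=1-p_i.$$
Since $1-p_i\ne p_{i+2}$, no vertex is the first member of one split pair and the second member of another.

Some $J_i$ consists entirely of first members, since otherwise there is a triple with no split pair. Rotate the indices so that this set is $J_1$. Then no pair in $J_3\times J_1$ is split. Hence each $y\in J_2$ forms split pairs either with all of $J_1$ or with all of $J_3$.

Suppose both alternatives occur. Take split pairs $(x,y)\in J_1\times J_2$ and $(y',w)\in J_2\times J_3$. Consider the partitions $(J,N(x),N(y))$ and $(J,N(w),N(y'))$, with the notation of Lemma 6. Here $I_2\setminus J_2\preceq P$ and $I_3\cap N(x)\preceq Q$, so $P\cap I_2$ and $Q\cap I_3$ are non-empty. A vertex of $P\cap I_2$ has no neighbour in $J_2$, so the degree condition gives it a neighbour in $P'$. Likewise a vertex of $Q\cap I_3$ has a neighbour in $Q'$. So Lemma 6 applies.

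After another rotation if necessary, we may therefore assume that all pairs in $J_1\times J_2$ are split. Fix such a pair $(x,y)$ and partition $V$ into $C=J_3$ and
$$A_1=I_1\cap N(y),\quad A_2=J_1,\quad A_3=I_3\cap N(y),$$
$$B_1=I_2\cap N(x),\quad B_2=J_2,\quad B_3=I_3\cap N(x).$$
The $A_i$ have measures $1-p_1,p_1,p_1$, and the $B_i$ have measures $1-p_2,p_2,p_2$. Let $A$ and $B$ be their respective unions.

Every vertex of $A_2$ has neighbourhood $\approx B_1\cup B_3$, and every vertex of $B_2$ has neighbourhood $\approx A_1\cup A_3$. Thus $B_3$ is anticomplete to $B_2$. It also has no edges to $B_1\cup I_3$. The degree condition, and the symmetric argument for $A_3$, give
$$I_3\cap N(x)\text{ is complete to }I_1,\qquad I_3\cap N(y)\text{ is complete to }I_2.\tag{4}$$
This derivation is unaffected if null sets are first removed from $J_1$ and $J_2$. We conclude that $A_i$ is complete to $B_j$ whenever $i\ne j$.

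By (1), the closed sets $D_1=D(A\cup C)$, $D_2=D(B\cup C)$ and $D_3=D(A_1\cup B_1)$ are independent. Let $z'$ lie outside all three, and put $K=N(z')$. We claim that
$$C\preceq K,\qquad \mu(K)=\mu(A\setminus K)=1,\qquad K\cap A\text{ is complete to }B\setminus K.\tag{5}$$

Since $K$ touches both $A$ and $B$, we have $K\preceq A_i\cup B_i\cup C$ for some $i$. For $i=2,3$ this set has measure 1, and (5) follows.

If $i=1$, then $K$ also touches $C$, so $z'$ is rainbow. Take any $x'\in K\cap A_1$, $y'\in K\cap B_1$ and $w'\in K\cap C$. The pair $(y',w')$ is not split, because none of $K,N(y'),N(w')$ touches $B_3$. Similarly $(w',x')$ is not split, because of $A_3$. So every such pair $(x',y')$ is split, and (4) holds for $x',y'$.

There are no edges from $C$ to $J_1\cup J_2$, so (4) shows that neither $N(x')$ nor $N(y')$ touches $C$. Moreover, $N(x')$ avoids $A$ and $N(y')$ avoids $B$. Since $K,N(x'),N(y')$ partition $V$, we get $C\preceq K$, $N(x')\approx B\setminus K$ and $N(y')\approx A\setminus K$. This proves (5).

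Thus $D_1,D_2,D_3$ and $\{v:C\preceq N(v)\}$ are four closed independent sets covering $V$.

It remains to show that $G$ is 3-colourable. Suppose $v\in D_1$ is adjacent both to some $u\in D_3$ and to some $z'$ as above. By (5), $N(v)\approx A\setminus K$, so $N(u)\preceq(K\cap A)\cup B_1$. As $\mu(B_1)<1$, the set $N(u)$ touches $K\cap A$, and so it does not touch $B\setminus K$. Then $N(u)\preceq K\setminus C$, which has measure less than 1, a contradiction.

Now give $D_2$ colour 1, give $D_3\setminus D_2$ colour 2, and give $V\setminus(D_1\cup D_2\cup D_3)$ colour 3. Each remaining vertex lies in $D_1$ and can take colour 2 or 3. So $G$ is good. ∎

## 4. Finite weighted graphs

**Lemma 7.** *Every blow-up of an Andrásfai or Vega graph has a set of at most four vertices that meets every maximal independent set.*

*Proof.* It suffices to consider the graphs themselves. The Andrásfai graph $\Gamma_q$ has vertex set $\mathbb Z_{3q-1}$, with two residues adjacent when their difference lies in $\{q,\dots,2q-1\}$. An independent set containing 0 lies in $(-q,q)$, and its extreme elements differ by less than $q$. So the maximal independent sets are the intervals of $q$ consecutive residues. Each of them meets $\{0,q,2q\}$.

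A Vega graph is built from $\Gamma_q$, $q\ge2$, divided into intervals $C_1=[0,q-1]$, $C_2=[q,2q-1]$ and $C_3=[2q,3q-2]$. Add vertices $x_i,y_i$ joined to all of $C_i$, and the edges $x_iy_j$ for $i\ne j$. Add adjacent vertices $x,y$, with $x$ joined to all $x_i$ and $y$ joined to all $y_i$. Finally, one may delete either or both of $y$ and $2q-1$.

Suppose a maximal independent set avoids $\{x,x_1,x_2,x_3\}$. It contains a neighbour of $x$, which must be $y$, so it contains no $y_i$. It also contains a neighbour of each $x_i$, so it meets each $C_i$. But no interval of $q$ residues meets all three $C_i$. ∎

A *perfect hexagon* in a finite graph is a 6-cycle on which every vertex of the graph has exactly two neighbours.

**Lemma 8.** *A 4-regular maximal triangle-free graph on 12 vertices has independence number 4 and contains a perfect hexagon.*

*Proof.* Suppose $S$ is an independent 5-set. The other seven vertices span $24-20=4$ edges. None of the seven is isolated in this subgraph, since each has a non-neighbour in $S$ and a common neighbour with it. The subgraph has at least three components, so one of them is a single edge. Its ends each have three neighbours in $S$, which gives a triangle. Hence the independence number is 4.

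Suppose two vertices $u,u'$ have $c\ge3$ common neighbours. There are $c+2$ other vertices adjacent to neither. They contain no triangle and no independent triple, so $c=3$ and they form a 5-cycle $d_0\dots d_4$. The two vertices adjacent to exactly one of $u,u'$ are adjacent, since $N(u)\cup N(u')$ is not independent.

Each of the five vertices of $N(u)\cup N(u')$ is therefore joined to exactly one pair $\{d_{h-1},d_{h+1}\}$. If this pair is used $n_h$ times, then regularity gives $n_{h-1}+n_{h+1}=2$ for all $h\in\mathbb Z_5$. So each pair is used once, say by $w_h$. The two adjacent $w_h$ have consecutive indices. We may thus assume that $w_0w_1$ is an edge, $N(u)=\{w_0,w_2,w_3,w_4\}$ and $N(u')=\{w_1,w_2,w_3,w_4\}$. This determines the graph, and $u'w_2d_1d_0d_4w_3$ is a perfect hexagon.

Otherwise any two vertices have at most two common neighbours. Fix $v$ with $N(v)=\{1,2,3,4\}$. The other seven vertices have traces on $N(v)$ of size 1 or 2, with total size 12. So the traces are five distinct pairs and two singletons. Say $\{1,2\}$ is the missing pair; regularity then shows that the singletons are $\{1\}$ and $\{2\}$.

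Write $s_T$ for the vertex with trace $T$. Adjacent vertices have disjoint traces, so regularity forces the paths $s_1s_{34}s_2$, $s_1s_{24}s_{13}s_2$ and $s_1s_{23}s_{14}s_2$. This determines the graph, and $v,1,s_1,s_{34},s_2,2$ is a perfect hexagon. ∎

In the rest of this section a *weighting* is a non-negative function $\nu$ on the vertices with total 3, and $d_\nu(v)=\nu(N(v))$. It is essential that weight zero is allowed.

**Proposition 9.** *If a finite triangle-free graph has a weighting $\mu$ with $d_\mu(v)\ge1$ for every vertex $v$, then it is 4-colourable.*

*Proof.* Take a counterexample $(G,\mu)$ whose support $U$ is as small as possible. We may assume that $G$ is maximal triangle-free. Put $H=G[U]$, and call $N(v)\cap U$ the *trace* of $v$.

**Step 1: replacing $G$ by a graph of independent sets.**

The graph $G$ is not degenerate. Otherwise $U=S\cup W$, where $\mu(S)=2$, $\mu(W)=1$, and $S$ is complete to $W$. Every trace then equals $W$ or lies in $S$. Vertices of the first kind are independent. Adjacent vertices of the second kind have complementary traces in $S$, so these vertices induce a bipartite graph. This would give $\chi(G)\le3$.

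By Proposition 4, $G$ therefore has no tripartition.

Any two non-adjacent vertices $u,v$, possibly equal, have a common neighbour $w$. They also have one in $U$, since otherwise the traces of $u,v,w$ form a tripartition. So every trace is a maximal independent set of $H$, and two vertices are adjacent exactly when their traces are disjoint. Distinct vertices of $U$ have distinct traces, since otherwise we could merge their weights.

Let $\mathcal K$ be the graph whose vertices are all maximal independent sets of $H$ of weight at least 1, with disjoint sets adjacent. It is triangle-free because there is no tripartition. Taking traces maps $G$ homomorphically to $\mathcal K$ and identifies $H$ with an induced subgraph of $\mathcal K$. Under this identification, $u\in U$ is adjacent to $I\in\mathcal K$ exactly when $u\in I$.

Thus $(\mathcal K,\mu)$ is also a counterexample, and any two non-adjacent vertices of $\mathcal K$ have a common neighbour in $U$. Minimality of $U$ gives:

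**(M)** If a weighting $\nu$ supported in $U$ has $d_\nu\le1$ on all of $\mathcal K$, then $\nu=\mu$.

Indeed, otherwise take the largest $\lambda$ for which $\mu+\lambda(\mu-\nu)$ is non-negative. This weighting has all degrees at least 1 and smaller support.

**Step 2: every independent set of $H$ has weight at most 1.**

Let $\mathcal K'$ be any induced subgraph of $\mathcal K$ containing $U$. It is maximal triangle-free, and every vertex of $\mathcal K$ has a maximal independent set of $\mathcal K'$ as its neighbourhood in $\mathcal K'$. If $\mathcal K'$ were a blow-up of an Andrásfai or Vega graph, Lemma 7 would cover $\mathcal K$ by four neighbourhoods, giving a 4-colouring.

So by Theorem A there is a sequence of $3m$ vertices of $\mathcal K'$, with $m\in\{2,3,4\}$, such that each vertex of $\mathcal K'$ is adjacent to at most $m$ terms. Giving each term weight $1/m$ yields a weighting $\xi$ with $d_\xi\le1$ on $\mathcal K'$. Call $\xi$ a *certificate* for $\mathcal K'$.

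If a weighting $\mu'$ has support exactly $U$ and $d_{\mu'}\ge1$ on $\mathcal K'$, then
$$3\ge\sum_u\mu'(u)d_\xi(u)=\sum_x\xi(x)d_{\mu'}(x)\ge3.$$
Hence
$$d_\xi=1\text{ on }U,\qquad d_{\mu'}=1\text{ on the support of }\xi.\tag{6}$$

Let $\mathcal R$ be the compact convex set of weightings $\nu$ supported in $U$ with $d_\nu=1$ on $U$. It contains any certificate for $H$, so it is non-empty. Choose $\nu\in\mathcal R$ minimising
$$\Phi(\nu)=\sum_{v\in\mathcal K}\max\{d_\nu(v)-1,0\}^2.$$
Suppose that $Z=\{v\in\mathcal K:d_\nu(v)>1\}$ is non-empty, and let $\xi$ be a certificate for $\mathcal K[U\cup Z]$. By (6) with $\mu'=(\mu+\nu)/2$, we have $\xi\in\mathcal R$. The derivative of $\Phi$ at $\nu$ in the direction $\xi-\nu$ is
$$2\sum_{v\in Z}(d_\nu(v)-1)(d_\xi(v)-d_\nu(v))<0,$$
a contradiction. So $Z=\varnothing$, and (M) gives $\nu=\mu$. This proves the assertion of Step 2.

In particular, **$H$ is not 3-colourable**, since a 3-colouring would be a tripartition.

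**Step 3: $H$ has a homomorphism to $\Lambda$.**

A perfect hexagon $x_1y_2x_3y_1x_2y_3$ of $H$ gives such a homomorphism, with classes
$$A_i=N_H(y_j)\cap N_H(y_k),\quad B_i=N_H(x_j)\cap N_H(x_k),\quad C_i=N_H(x_i)\cap N_H(y_i).\tag{7}$$

Take a certificate $\xi$ for $H$. Blow $H$ up to a graph $\hat H$ in which the $3m$ terms become a set $X$ of distinct vertices. By (6), every vertex of $\hat H$ has exactly $m$ neighbours in $X$. So $\hat H[X]$ is $m$-regular, and parity excludes $m=3$. If $m=2$, then $X$ is a hexagon and projects to a perfect hexagon of $H$.

Let $m=4$. If $X$ splits into three independent 4-sets, apply Proposition 4 to $\hat H$, with weight $1/4$ on each vertex of $X$ and zero elsewhere. All degrees equal 1, so this graph is not degenerate and has a homomorphism to $\Lambda$.

Otherwise $\hat H[X]$ is maximal triangle-free. Indeed, two non-adjacent vertices of $X$ have a common neighbour in $\hat H$. If they had none in $X$, the neighbourhoods of these three vertices would split $X$ into independent 4-sets.

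By Lemma 8, every independent set of $H$ now has $\xi$-weight at most 1. So $\xi=\mu$ by (M), and every vertex of $H$ has a copy in $X$. The hexagon from Lemma 8 therefore projects to a perfect hexagon of $H$.

**Step 4: the independent sets of $H$.**

Fix a homomorphism $H\to\Lambda$, with classes $A_i,B_i,C_i$ and unions $A,B,C$. If $H$ has a perfect hexagon, choose the classes as in (7).

The six independent sets $P_i=A_j\cup A_k\cup C_i$ and $Q_i=B_j\cup B_k\cup C_i$ cover $U$ twice. By Step 2 each has weight exactly 1 and is a vertex of $\mathcal K$.

Each $B_i$ is non-empty, since otherwise $P_j,P_k,Q_i$ would 3-colour $H$. Each $C_j\cup C_k$ contains an edge, since otherwise $A$, $Q_i$ and $B_i\cup C_j\cup C_k$ would 3-colour $H$.

Let $(Y_1,Y_2,Y_3)$ be one of the triples $(A_i,B_i,C_i)$ or $(C_1,C_2,C_3)$. It corresponds to a triangle of $\Lambda$, and every other vertex of $\Lambda$ has exactly one neighbour in that triangle. So non-adjacent vertices in two different classes of the triple have a common neighbour in the third.

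A *winding hexagon* is a 6-cycle that passes through $Y_1,Y_2,Y_3,Y_1,Y_2,Y_3$ in this order. By the previous paragraph, any independent triple with one vertex in each $Y_h$ lies on a winding hexagon.

Every vertex of $H$ has at most two neighbours on a winding hexagon. For vertices outside the three classes this follows from the structure of $\Lambda$; for those inside, it follows from triangle-freeness. The six weighted degrees sum to at least 6, so the hexagon is perfect. We draw three consequences.

**(a)** *No independent set meets all of $A_i,B_i,C_i$.* In fact there is no winding hexagon on these classes. Being perfect, it would have a vertex in $C_i$ adjacent to all of $C_j\cup C_k$, and this set contains an edge.

**(b)** *The sets $N(v)\cap C_i$, for $v\in B_i$, are nested.* Otherwise there are $v,v'\in B_i$ and $w,w'\in C_i$ with edges $vw',v'w$ and non-edges $vw,v'w'$. Take common neighbours $u\in A_i$ of $v,w$ and $u'\in A_i$ of $v',w'$. Then $uvw'u'v'w$ is a winding hexagon, which was just excluded.

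**(c)** *No $I\in\mathcal K$ meets all of $C_1,C_2,C_3$.* Otherwise three vertices of $I$ lie on a winding hexagon in $C$. As it is perfect, the one in $C_i$ is adjacent to all of $A_i\cup B_i$. So $I\subsetneq C$, and $\mu(C)>1$. Summing the weights of the $P_i$ and of the $Q_i$ gives $\mu(A)=\mu(B)=(3-\mu(C))/2<1$.

Since $H$ has a perfect hexagon, our classes come from one, say $X$. An independent set containing three vertices of $X$ contains all $x_i$ or all $y_i$, and so lies in $A$ or in $B$. Thus every member of $\mathcal K$ contains at most two vertices of $X$. By (M), $\mu$ gives weight $1/2$ to each vertex of $X$. Then $H$ is a hexagon, although it is not 3-colourable. This proves (c).

**Step 5: colouring $\mathcal K$.**

Use three colours for the neighbourhoods of $Q_1,Q_2,Q_3$ in $\mathcal K$. Let $I$ be uncoloured, so that $I$ meets every $Q_i$.

By (c), $I$ misses some $C_i$. Since it meets $Q_i$, it meets $B_j\cup B_k$.

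We claim that $I$ misses $A$. For $h\ne h'$, all edges between $A_h$ and $B_{h'}$ are present, because $a_h$ and $b_{h'}$ have no common neighbour in $\Lambda$. So if $I$ met $A$, it would lie in some $A_h\cup B_h\cup C$ and meet both $A_h$ and $B_h$. By (a) it would then miss $Q_h$, a contradiction.

Thus $I$ misses $A\cup C_i$, and maximality gives $B_i\subseteq I$. So $I$ meets at least two of $B_1,B_2,B_3$.

Using (b), choose $v_h\in B_h$ whose neighbourhood in $C_h$ is smallest. A maximal independent set that misses $A$ and meets $B_h$ contains $v_h$. Hence every uncoloured $I$ contains two of $v_1,v_2,v_3$. Any two uncoloured sets therefore intersect, and all of them can take a fourth colour. This contradicts $\chi(\mathcal K)\ge5$. ∎

## 5. Stability

**Proposition 10.** *Let $r\ge3$. Let $G_s$ be $K_r$-free graphs on $n_s$ vertices with $\delta(G_s)\ge(\theta_r-o(1))n_s$ and $\chi(G_s)\ge r+2$. Give them uniform weights of total $2r-3$. Then their limit $G$ contains $r-2$ disjoint internal sets of measure 2, each anticomplete to itself.*

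*Proof.* Every non-neighbourhood $M(v)=V\setminus N(v)$ has measure at most 2. We use induction on $r$.

**The case $r=3$.** We may add edges so that each $G_s$ is maximal triangle-free. The limit is not 4-coverable, so by Proposition 4 it suffices to find a tripartition. Suppose there is none.

Then there is $\gamma>0$ such that, for most $s$, any two non-adjacent vertices of $G_s$, possibly equal, have at least $\gamma n_s$ common neighbours. Otherwise pairs of minimum codegree, together with a common neighbour, would give three neighbourhoods that partition the limit up to null sets.

This codegree condition bounds the number of distinct neighbourhoods, as shown by Liu, Shangguan, Skokan and Xu [13]. We include a short proof, writing $n=n_s$ and letting $e(X,Y)$ count adjacent ordered pairs.

Suppose $w\in N(u)\setminus N(u')$. The set $N(w)\cap N(u')$ has at least $\gamma n$ vertices. None is adjacent to $u$, so each has at least $\gamma n$ neighbours in $N(u)$. Hence
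$$e(N(u),N(u'))\ge\gamma^2n^2,\qquad e(N(u),N(u))=0.$$
The weak regularity lemma [7] gives a partition into $O_\gamma(1)$ parts $V_a$, with densities $d_{ab}\in[0,1]$, such that for all $X,Y$,
$$\Big|e(X,Y)-\sum_{a,b}d_{ab}|X\cap V_a||Y\cap V_b|\Big|\le\gamma^2n^2/3.$$
So the vectors $(|N(u)\cap V_a|/n)_a$ belonging to distinct neighbourhoods are at $\ell_1$-distance at least $\gamma^2/3$. There are thus $O_\gamma(1)$ distinct neighbourhoods.

Consequently most $G_s$ are blow-ups of one finite triangle-free graph $F$, and $\chi(F)\ge5$. The limits of the class weights give a weighting of $F$ with all degrees at least 1. This contradicts Proposition 9.

**The case $r\ge4$.** As in the work of Goddard and Lyle [8], we try to split off an independent set. Let $Y$ be the ultraproduct of maximum independent sets of the $G_s$, and put $y=\mu(Y)\le2$.

Suppose first that $G-Y$ is $K_{r-1}$-free. Multiply its measure by $(2r-5)/(2r-3-y)\le1$ and apply induction. The conclusion supplies a vertex whose rescaled non-neighbourhood has measure 2. So the factor is 1 and $y=2$. Adding $Y$ to the $r-3$ sets given by induction finishes this case.

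Now suppose that $G-Y$ contains a $K_{r-1}$. Every $v\notin Y$ satisfies
$$\mu(Y\cap M(v))\le y-1.\tag{8}$$
To see this, take a neighbour $u\in Y$ of $v$, and extend $uv$ greedily to a $K_{r-2}$. Since $Y\cap M(v)\subseteq M(u)\cap M(v)$, the common neighbourhood of this clique has measure at least $1+\mu(Y\cap M(v))$. It is independent, so its measure is at most $y$.

Choose a clique $\{v_1,\dots,v_{r-1}\}$ in $G-Y$ and a vertex $u\in Y$ with as many edges between them as possible. Let $Y_a$ be the common neighbourhood of the $v_h$ with $h\ne a$. The sets $Y_a$ are independent, pairwise disjoint and of measure at least 1. Also $Y_a\subseteq M(v_a)$.

Call $a$ *tight* if some vertex of $Y$ has no neighbour in $Y_a$. In that case $\mu(Y_a\setminus Y)\le2-y$, and (8) forces
$$\mu(Y_a)=1,\qquad \mu(Y\cap Y_a)=\mu(Y\cap M(v_a))=y-1.$$
In particular, the sets $M(v_h)$ with $h\ne a$ then have measure 2 and are disjoint up to null sets.

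The vertex $u$ misses some vertex of the clique, say $v_1$. It has no neighbour in $Y_1$, since such a neighbour could replace $v_1$. So 1 is tight. The set $Y\setminus M(v_1)$ has measure 1, and almost every vertex in it misses exactly one vertex of the clique. Choose one, missing $v_2$ say. It lies in the independent set $Y_2$, so 2 is tight.

For $h\ge3$, the set $M(v_h)$ is now almost disjoint from all the other $M(v_a)$. So $Y_h\approx M(v_h)$ has measure 2. Such an $h$ exists because $r\ge4$, and therefore $y=2$. Tightness then gives $Y\preceq Y_1\cup Y_2$. After removing null sets, $Y,Y_3,\dots,Y_{r-1}$ are the required sets. ∎

## 6. Proofs of the main theorems

### Proof of Theorem 3

Suppose there is a sequence of counterexamples with $b=o(n)$. Put $\rho=n/(2r-3)$. Every vertex has at most $2\rho+b$ non-neighbours, counting itself.

In the limit, each set given by Proposition 10 is complete to its complement. So along a subsequence the vertex set has a partition $S_1^0,\dots,S_{r-2}^0,W$ with $|S_i^0|=(2+o(1))\rho$, in which only $o(n^2)$ pairs from different parts are non-adjacent. Consequently:

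**(∗)** Any subsets of size $\Omega(n)$, taken from distinct parts, contain a clique with one vertex in each subset.

Since $G$ is $K_r$-free, there is $\eta=o(1)$ such that every vertex has at most $\eta n$ neighbours in some part. Let $S_i$ consist of the vertices with at most $\eta n$ neighbours in $S_i^0$, and let $T$ be the set of remaining vertices.

Each vertex of $S_i$ is adjacent to all but $o(n)$ vertices outside $S_i^0$. So the $S_i$ are disjoint, and they are independent by (∗). All but $o(n)$ vertices are adjacent to almost everything outside their original part. Hence $S_i$ differs from $S_i^0$, and $T$ differs from $W$, in $o(n)$ vertices. Each vertex of $T$ has $o(n)$ neighbours in $T$, and therefore at most $(1+o(1))\rho$ non-neighbours outside $T$.

Let $uv$ be an edge in $T$. By (∗), its ends have only $o(n)$ common neighbours in some $S_i$. So each of $u,v$ misses $(\frac12+o(1))|S_i|$ vertices of $S_i$ and $o(n)$ vertices of every other $S_h$. By (∗) again, $u$ and $v$ have no common neighbour at all in $S_i$. The index $i$ is determined by either end, so it is constant on each non-trivial component of $G[T]$.

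Let $B$ be any non-bipartite component of $G[T]$, with index $i$. One exists because $\chi(G)\ge r+2$. Each vertex of $B$ misses $\Omega(n)$ vertices of $S_i$, so $|B|=o(n)$. Averaging the number of non-neighbours over $S_i$ gives
$$|S_i|+\tfrac25|B|\le2\rho+b.$$
Also $|S_h|\le2\rho+b$ for all $h$, so $|S_i|+|T|\ge3\rho-(r-3)b$.

Take a shortest odd cycle in $B$, of length $\ell$. A vertex of $S_i$ has at most $(\ell-1)/2$ neighbours on it. A vertex of $B$ has at most three, by minimality of $\ell$. A vertex of $T\setminus B$ has none. Counting the non-neighbours of the vertices of the cycle,
$$\begin{aligned}\ell(2\rho+b)&\ge\ell(|S_i|+|T|)-\tfrac{\ell-1}2|S_i|-3|B|\\&\ge\ell\big(3\rho-(r-3)b\big)-\tfrac{\ell-1}2\big(2\rho+b-\tfrac25|B|\big)-3|B|.\end{aligned}$$
It follows that
$$rb\ell\ge\rho+\frac{\ell-16}{5}|B|.$$
Since $b$ and $|B|$ are $o(n)$, we eventually have $\ell>32$. Then $rb\ell\ge\rho+\ell|B|/10$. Hence $b>0$, $|B|\le10rb$ and $\ell\ge\rho/(rb)\ge n/(2r^2b)$. So the graphs are eventually not counterexamples, a contradiction. ∎

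### Proof of Theorem 1

Put $d=t-r\ge2$.

**Upper bound.** Let $G$ be $K_r$-free with $\chi(G)\ge t$, and put $b=\max\{0,\theta_rn-\delta(G)\}$. If $b>\varepsilon n$, we are done. Otherwise apply Theorem 3. After the $r-2$ independent sets are deleted, some component has chromatic number at least $d+2$. By Theorem B,
$$\frac{n}{2r^2b}<c_d(10rb)^{1/d}.$$
Thus $b\ge cn^{d/(d+1)}$ for some $c=c(r,t)>0$. This holds for every $n$, so it also proves Corollary 2.

**Lower bound.** We use a quantitative form of the Borsuk–Hajnal graph of [15]. First let $r=3$, and put $\eta=n^{-1/(d+1)}$.

Choose a set $P=-P$ of $O(\eta^{-d})$ points on the unit sphere $\mathbb S^d$ such that every point of the sphere is within Euclidean distance $\eta$ of $P$. Partition the sphere into measurable cells $\Omega_p$, for $p\in P$, with $\Omega_p$ within distance $\eta$ of $p$. Let $\sigma$ be the uniform probability measure on the sphere.

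The vertex set consists of $P$, sets $S_p$ of size $\lfloor\frac{2n}3\sigma(\Omega_p)\rfloor+1$ for $p\in P$, and a set $W$ that brings the total to $n$. The edges are as follows.

* Join $x,y\in P$ if $\|x+y\|\le2\eta$.
* Join $x\in P$ to all of $S_p$ if $\langle x,p\rangle>\eta$.
* Join $W$ to every $S_p$.

For small $\eta$ there is no triangle in $P$. Adjacent $x,y\in P$ have no common neighbour in $S_p$, because $\langle x+y,p\rangle\le2\eta$. So the graph is triangle-free.

A vertex $x\in P$ is joined to $S_p$ whenever $\Omega_p$ meets the cap $\{q:\langle x,q\rangle>2\eta\}$, which has measure $\frac12-O(\eta)$. Also $|W|\ge n/3-2|P|$. Therefore
$$\delta\ge n/3-O(\eta n+\eta^{-d})=n/3-O(n^{d/(d+1)}).$$

Suppose the graph has a $(d+2)$-colouring, with a vertex of $W$ coloured $d+2$. No $S_p$ uses this colour. Following Mycielski's argument, recolour each $x\in P$ of colour $d+2$ with the colour of a vertex of $S_{-x}$. That vertex is adjacent to all neighbours of $x$ in $P$, so we obtain a proper $(d+1)$-colouring of $P$.

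The closed $\eta$-neighbourhoods of the $d+1$ colour classes cover $\mathbb S^d$. By the Borsuk–Ulam theorem, one of them contains two antipodal points. This gives $x,y\in P$ of the same colour with $\|x+y\|\le2\eta$, a contradiction. Hence $\chi\ge d+3$.

For $r>3$, build this graph on $\lceil3n/(2r-3)\rceil$ vertices and join it to a balanced complete $(r-3)$-partite graph on the remaining vertices. The result is $K_r$-free, has chromatic number at least $d+r=t$, and has minimum degree at least $\theta_rn-O(n^{d/(d+1)})$. ∎
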